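\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\KL}{KL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{Quantile sketching is complete:\\ deterministic streaming as robust sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
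\maketitle

\begin{abstract}
A small random sample of a data stream is enough to estimate its quantiles, its heavy hitters and many other statistics up to additive error. Some of these tasks also have small deterministic sketches, each found by its own argument. For other tasks, such as counting distinct elements, determinism is known to be expensive. We give a general criterion that separates the two cases.

We show that one problem, estimating ranks under many total orders of the universe at once, is \emph{complete} for deterministic insertion-only streaming. Any deterministic $S$-bit algorithm for an order-invariant problem can be replaced by a quantile sketch for $2^{\tO(S)}$ orders, if its answer only has to be correct after changing a $\delta$ fraction of the stream. The same holds for $p$-pass algorithms, with $pS$ in place of $S$, and for one-pass pseudo-deterministic algorithms with short answers, even quantum ones. Each such algorithm therefore yields a deterministic, fully mergeable sketch of size $\tO(S)$. It also yields an algorithm that reads $\tO(S)$ random samples and tolerates adversarial corruption. Here $\tO$ hides factors polynomial in $1/\delta$ and in the logarithms of the stream length and the universe size.

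Conversely, any estimator that uses $s$ samples can be replaced by a deterministic sketch of size $\tO(s^2)$, and of size $\tO(s)$ if it tolerates corruption. Thus, for every Lipschitz statistic, deterministic streaming space equals robust sample complexity up to these factors, and neither extra passes nor one-pass pseudo-determinism can reduce it further.
\end{abstract}

\thispagestyle{empty}
\newpage
\tableofcontents
\newpage

\section{Introduction}

A streaming algorithm reads elements $x_1,\dots,x_n$ of a universe $[U]$ and must answer a question about them with far less memory than the data occupies. We count memory in bits, or in words of $\log n+\log U$ bits. Deterministic algorithms are particularly valuable, because they never fail, even when the input depends on their earlier answers.

For a few problems, the deterministic complexity is known exactly. The Misra--Gries sketch~\cite{MG82} estimates all frequencies to within $\eps n$ in $O(\eps^{-1})$ words. Gupta, Singhal and Wu~\cite{GSW24} achieved the same bound for all ranks, improving on Greenwald and Khanna~\cite{GK01}, and Wang~\cite{Wan24} proved that both sketches are optimal. In contrast, any constant-factor approximation of the number of distinct elements takes linear space deterministically, although it is easy with randomness~\cite{AMS99,CK16}.

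What distinguishes the easy problems from the hard ones? When deletions are allowed there is a well-known answer: for sufficiently long streams, every algorithm can be replaced by a linear sketch~\cite{Gan08,LNW14}. The sketches above are not linear, and we know of no comparable description of insertion-only algorithms. In this work, we give one for deterministic algorithms with additive error.

\paragraph{The setting.} A \emph{problem} assigns to each stream in $[U]^n$ a nonempty set of correct answers, which does not depend on the order of the stream. An answer is \emph{$\delta$-correct} for $x$ if it is correct for some stream obtained from $x$ by replacing at most $\delta n$ elements. For additive-error problems, this relaxation only turns the error $\eps$ into $\eps+O(\delta)$. Examples are quantiles, heavy hitters, range counting, Tukey depth, empirical risk minimization with a bounded loss, and the value of a constraint satisfaction problem. As in~\cite{LNW14}, algorithms are nonuniform and pay only for the memory they keep between updates.

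We will reduce every problem that has a small-space algorithm to the following one.

\begin{problem}[Multi-order quantile sketch]\label{prob:multi}
Fix $m$ total orders $\preceq_1,\dots,\preceq_m$ on $[U]$ and an error $\gamma>0$. After reading the stream, estimate for every $j\in[m]$ and $a\in[U]$ the number of indices $t$ with $x_t\preceq_j a$, to within $\gamma n$.
\end{problem}

For $m=1$ this is ordinary quantile sketching. In general it is approximate range counting, where the ranges are the initial segments of the orders. It has a deterministic sketch whose size is only logarithmic in $m$. That sketch is \emph{fully mergeable}: the data can be split arbitrarily, and the sketches of the parts can be combined in any order.

Our reduction also applies to \emph{pseudo-deterministic} algorithms. These are randomized algorithms that have, on each stream, one correct answer which they return with probability at least $2/3$. To state the consequences for sampling, define a \emph{$\rho$-robust sampler} as follows. It receives $s$ independent uniform elements of the stream, after an adversary who sees the stream and the sample has replaced up to $\rho s$ of them. It must succeed with probability at least $9/10$.

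\begin{thm}\label{thm:main}
Let $0<\delta<1$. Suppose that a problem is solved by either
\begin{enumerate}[label=(\roman*),nosep]
\item a deterministic $p$-pass algorithm with $S$ bits, in which case let $K=pS+\log(nU)$; or
\item a one-pass pseudo-deterministic algorithm with $S\ge1$ bits or qubits and $b$-bit answers, in which case let $K=S\,(b+\log(nU))$.
\end{enumerate}
Then there are $2^{O(\delta^{-2}K\log U)}$ total orders on $[U]$ such that any solution to Problem~\ref{prob:multi} with error $\delta/4$ determines a $\delta$-correct answer. In particular, a $\delta$-correct answer can be found by
\begin{enumerate}[label=(\alph*),nosep]
\item a deterministic fully mergeable sketch of $O(\delta^{-4}K\log U\log^3 n)$ words;
\item a $\delta/8$-robust sampler with $O(\delta^{-4}K\log U)$ samples.
\end{enumerate}
\end{thm}

There is a converse. Call a problem \emph{numerical} if the correct answers for each stream form an interval of real numbers. This includes estimation problems and decision problems with a promise.

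\begin{thm}\label{thm:converse}
Suppose that a numerical problem has a sampler with $s$ samples. Then it has a deterministic fully mergeable sketch that always returns a correct answer and uses
\begin{enumerate}[label=(\alph*),nosep]
\item $O(\rho^{-2}s\log U\log^3 n)$ words, if the sampler is $\rho$-robust for some $0<\rho<1$;
\item $O((s+\log n)^2\log U\log^3 n)$ words, with no assumption of robustness.
\end{enumerate}
\end{thm}

Together, the two theorems characterize deterministic estimation. A \emph{Lipschitz statistic} is an order-invariant function $f\colon[U]^n\to[0,1]$ that changes by at most $1/n$ when one element is replaced.

\begin{cor}\label{cor:equiv}
Let $\eps\ge0$ and $0<\delta<1$. If a Lipschitz statistic can be estimated to within $\eps$ at cost $S\ge1$ in one of the five models of Table~\ref{tab:models}, then it can be estimated to within $\eps+\delta$ at cost $S\cdot\poly(\delta^{-1}\log(nU))$ in all five.
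\end{cor}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
\textbf{Model} & \textbf{Guarantee} & \textbf{Cost}\\\hline
Fully mergeable sketch & deterministic & bits\\
One pass & deterministic & bits\\
Many passes & deterministic & passes $\times$ bits\\
One pass, classical or quantum & pseudo-deterministic & bits or qubits\\
Uniform sampling & $\delta/16$-robust & samples
\end{tabular}
\caption{Five models that are equivalent for Lipschitz statistics.}
\label{tab:models}
\end{table}

The equivalence also gives a general method for lower bounds: it suffices to find one stream that its samples misrepresent. In Section~\ref{sec:lb} we use this to show that every constraint satisfaction problem is approximation resistant in all of these streaming models, up to nearly linear space.

\subsection{Discussion and further directions}

\paragraph{Necessity of the assumptions.} The polynomial dependence on $1/\delta$ in Theorem~\ref{thm:main} cannot be avoided. Binary search finds the exact median in $\log U$ passes and $O(1)$ words, whereas a $\delta$-correct median takes $\Omega(1/\delta)$ bits in one pass~\cite{HRR98}. Pseudo-determinism cannot be weakened to bounded error, because of distinct elements. Finally, robustness is needed for the linear bound in Theorem~\ref{thm:converse}, since the exponent $2$ in part (b) is optimal (Proposition~\ref{prop:square}).

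\paragraph{Limitations.} Our theorems determine space up to factors of $\poly(\delta^{-1}\log(nU))$. They do not replace sharp results for individual problems, such as that of~\cite{GSW24}, and we do not know the best overhead. The sketches we construct need not be time-efficient, although Section~\ref{sec:warmup} gives a sampler that simply runs the original algorithm. We do not treat problems that depend on the order of the stream, or algorithms that are both multi-pass and pseudo-deterministic.

\subsection{Related works}

\paragraph{Structure theorems.} The reduction to linear sketches is due to Ganguly~\cite{Gan08} for deterministic frequency estimation and to Li, Nguyen and Woodruff~\cite{LNW14} in general. Kallaugher and Price~\cite{KP20} study its limits. For insertion-only streams, the closest result is by Feldman, Muthukrishnan, Sidiropoulos, Stein and Svitkina~\cite{FMS10}. They make a one-pass deterministic algorithm mergeable when it computes a total symmetric function, and they show that this can fail when there is a promise or several correct answers. Theorem~\ref{thm:main} covers those cases at the price of the perturbation. Newman~\cite{New02} turns read-once branching programs into property testers, with a number of queries doubly exponential in the space.

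\paragraph{Lower bounds.} Chakrabarti and Kale~\cite{CK16} prove deterministic lower bounds for frequency moments and related statistics through multi-party equality. Our warm-up resembles their work in comparing identical blocks with differing ones. Pseudo-deterministic streaming was introduced by Goldwasser, Grossman, Mohanty and Woodruff~\cite{GGMW20}, who give both lower bounds and separations from determinism. A recent preprint~\cite{PD26} proves linear pseudo-deterministic lower bounds for frequency moments. These results concern specific problems.

\paragraph{Techniques.} We solve Problem~\ref{prob:multi} by the standard merge-and-reduce method~\cite{BCEG07,ACH13}. Our search for a reference distribution is the multiplicative weights argument of~\cite{TTV09,HR10}, with tests that depend on the current hypothesis as in~\cite{DKR21}. Editing a random sequence to control a conditional expectation is the idea behind online tampering attacks~\cite{EMM20}. The link between one-way communication and VC dimension is from~\cite{KNR99}. Blanc and Valiant~\cite{BV25} compare the adaptive corruption used here with oblivious corruption.

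\section{Preliminaries}

\subsection{Definitions for streams}

We assume $n,U\ge2$. The \emph{empirical distribution} of $x\in[U]^n$ is denoted $\mu_x$. For a distribution $\mu$ and a function $q$ on $[U]$, we write $\mu(q)=\E_{a\sim\mu}q(a)$. Let $d(x,y)$ be the least number of elements of $x$ that must be replaced to obtain a reordering of $y$. Equivalently,
\[
d(x,y)=n\cdot\max_{T\subseteq[U]}\bigl(\mu_x(T)-\mu_y(T)\bigr).
\]
We write $\ham$ for Hamming distance and $uv$ for the concatenation of $u$ and $v$. An \emph{initial segment} of an order $\preceq$ is a set $\{a':a'\preceq a\}$. Problem~\ref{prob:multi} thus asks for $\mu_x(T)$, to within $\gamma$, for each initial segment $T$.

An algorithm may update its memory in a way that depends on the current pass and position, and it reads its answer from its final state. A quantum algorithm applies a channel to its $S$ qubits for each element and makes a measurement at the end. A fully mergeable sketch consists of a state for each single element, a rule for merging two states, and a decoder. Its guarantee must hold for every binary tree of merges on the $n$ elements.

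\subsection{Other notation and tools}

We use $\log$ for base $2$ and $\ln$ for base $e$. We need three standard facts.

\begin{fact}[Hoeffding and Azuma; see~\cite{Hoe63}]\label{fact:hoeffding}
Suppose that the $i$-th increment of a martingale lies, given the past, in an interval of length $c_i$. Then the martingale exceeds its mean by $\lambda$ with probability at most $\exp(-2\lambda^2/\sum_i c_i^2)$. The bound $\exp(-2\lambda^2/r)$ also holds for a sum of $r$ values in $[0,1]$ drawn without replacement. Moreover, $\ln\E e^{\lambda X}\le\lambda\E X+\lambda^2/8$ for any random variable $X\in[0,1]$.
\end{fact}

\begin{fact}[Sauer~\cite{Sau72}]\label{fact:sauer}
A family of subsets of an $R$-element set with VC dimension at most $D$ has at most $(R+1)^D$ members.
\end{fact}

\begin{fact}[Nayak~\cite{Nay99}]\label{fact:nayak}
Suppose that $D$ bits are encoded in $S$ qubits so that any one bit can be recovered with probability at least $2/3$. Then $S\ge(1-H(2/3))D\ge D/13$, where $H$ is the binary entropy.
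\end{fact}

\section{Technical overview}

Approximate ranks say very little about what an algorithm does on a given stream, since its state may depend on every element. We use two freedoms instead: we may reorder the stream, and we may edit a few elements. We never have to find the edited stream. We only have to know that it exists.

\paragraph{Steering the algorithm.} Fix a reference distribution $\nu$ on $[U]$, and let $o$ be the algorithm's most likely answer on $n$ independent draws from $\nu$. For a prefix $u$, let $h(u)$ be the probability of the answer $o$ when the rest of the stream is drawn from $\nu$. If the next element is drawn from $\nu$, then $h$ is unchanged in expectation.

We would like to feed the algorithm the elements of the true stream $x$ in random order. Sort the universe by the value of $h(ua)$, so that the elements $a$ that hurt the most come first. Suppose that, \emph{in this order}, the ranks under $\mu_x$ and under $\nu$ agree to within $\gamma$. Whenever the next element falls in the lowest $\gamma$ fraction, we replace it by the top element. The result stochastically dominates $\nu$, so $h$ does not decrease in expectation. We therefore reach the answer $o$ with noticeable probability after about $\gamma n$ edits. This is where quantiles enter.

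\paragraph{There are few orders.} Each prefix defines its own order. For a deterministic algorithm, however, the order depends only on the position and the memory state, so there are at most $n2^S$ orders. For a pseudo-deterministic algorithm we must not look at the state, since the edits would then depend on its random coins. We define $h$ from its canonical answers, and estimate $h$ on a fixed set of test suffixes. A VC dimension bound shows that few estimates are possible.

\paragraph{Choosing the reference.} The orders depend on $\nu$, and $\nu$ must match $\mu_x$ in those same orders. Multiplicative weights resolves this circularity. If one of the orders of $\nu$ reveals a mismatch, we update $\nu$, and this can happen only $O(\gamma^{-2}\log U)$ times. We list in advance the orders of every $\nu$ that could arise. The list is exponentially long, but the sketch pays only for its logarithm.

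\paragraph{The converse.} The probability that a sampler accepts is a polynomial in $\mu_x$. Its gradient is an average of $U^{O(s)}$ fixed functions, and merge-and-reduce preserves all of them. If the sampler is robust, we can use the distance to its accepting set, which has bounded gradient. Otherwise, we smooth the sampler so that these functions have root mean square $O(\sqrt s)$, which costs another factor of $s$.

\section{Warm up: running the algorithm on a sample}\label{sec:warmup}

For deterministic algorithms, one consequence of Theorem~\ref{thm:main} has a direct proof with better parameters. We can run the unchanged algorithm on a small sample, repeated many times. Later sections do not depend on this one.

\begin{prop}\label{prop:warmup}
Suppose that a deterministic $p$-pass algorithm with $S$ bits solves a problem. Let $s$ divide $n$ and satisfy $s\ge2\delta^{-2}\ln(10n4^{pS})$. Let $z$ be a sequence of $s$ elements drawn from $x$ without replacement. With probability at least $9/10$, for every $z'$ with $\ham(z,z')\le\delta s$, the answer on $n/s$ copies of $z'$ is $2\delta$-correct for $x$.
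\end{prop}

\begin{proof}
Divide the positions into $n/s$ blocks of length $s$. A \emph{transition} $e$ specifies a block and, for each pass, the states at the beginning and the end of that block. There are at most $n4^{pS}$ transitions. Let $B_e\subseteq[U]^s$ be the set of block contents that realize $e$, and discard $e$ if $B_e$ is empty. Put $\phi_e=\E\ham(z,B_e)$.

Reveal the sampled positions one at a time. The completions of two choices for the next position can be coupled by swapping those two positions, which changes at most two entries of $z$. So the increments of the Doob martingale of $\ham(z,B_e)$ lie in intervals of length $2$. By Fact~\ref{fact:hoeffding} and a union bound, with probability at least $9/10$ we have $\phi_e\le\ham(z,B_e)+\delta s$ for all $e$.

Assume this, and let $e_1,\dots,e_{n/s}$ be the transitions of the run on the copies of $z'$. Since $z'\in B_{e_j}$, we have $\phi_{e_j}\le2\delta s$. Now shuffle $x$ uniformly. Each block is distributed as $z$, so moving block $j$ into $B_{e_j}$ for every $j$ takes at most $2\delta n$ edits in expectation. Fix a shuffle for which it takes at most this many. On the edited stream, the algorithm makes the same transitions and returns the same answer.
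\end{proof}

\section{Our reduction to quantile sketching}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. Section~\ref{sec:covers} isolates the one property of the algorithm that we use. Section~\ref{sec:steering} proves the steering lemma, and Section~\ref{sec:reference} constructs the orders and the decoder. Section~\ref{sec:space} bounds the space and the number of samples.

\subsection{From algorithms to covers}\label{sec:covers}

\begin{definition}\label{def:cover}
A \emph{cover} for a problem consists of sets $L_1,\dots,L_M$ with union $[U]^n$ and answers $o_1,\dots,o_M$, where $o_i$ is correct for every stream in $L_i$. It has \emph{width} $W$ if for all $i\in[M]$, all $0\le t<n$ and all $V\subseteq[U]^{n-t}$ with $|V|\le(4nUM)^3$, there are at most $W$ distinct sets of the form
\[
\{v\in V: uv\in L_i\},\qquad u\in[U]^t.
\]
We call this set the \emph{trace} of $u$ on $V$. The \emph{cost} of the cover is $\kappa=\ln(4nUMW)$.
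\end{definition}

\begin{lemma}\label{lem:cover}
Under either hypothesis of Theorem~\ref{thm:main}, the problem has a cover of cost $O(K)$.
\end{lemma}

\begin{proof}
In case (i), group the streams by the states $c_1,\dots,c_p$ in which the passes end, and let $c_0$ be the initial state. This gives $M\le2^{pS}$ sets, and the answer is constant on each. Whether $uv$ lies in the set for $(c_1,\dots,c_p)$ depends on $u$ only through $p$ states: those reached by reading $u$ in pass $j$ from state $c_{j-1}$, for $j\in[p]$. So we may take $W=2^{pS}$.

In case (ii), group the streams by their canonical answer, so that $M\le2^b$. Suppose that the traces for $L_i$ shatter suffixes $v_1,\dots,v_D$. For each $w\in\{0,1\}^D$, choose a prefix $u_w$ such that $u_wv_j\in L_i$ exactly when $w_j=1$. Given the memory after $u_w$, we can recover $w_j$ with probability at least $2/3$, by continuing on $v_j$ and testing whether the answer is $o_i$. Fact~\ref{fact:nayak} gives $D\le13S$. By Fact~\ref{fact:sauer}, we may take $W=((4nUM)^3+1)^{13S}$.
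\end{proof}

For the rest of this section, fix a cover with parameters $M$, $W$ and $\kappa$.

\subsection{Steering a stream}\label{sec:steering}

\begin{lemma}[Steering]\label{lem:steer}
For every distribution $\nu$ on $[U]$, there are an index $i(\nu)\in[M]$ and a list $\cO(\nu)$ of at most $nW$ total orders with the following property. Suppose that $x\in[U]^n$ and $\gamma\ge0$ satisfy
\begin{equation}\label{eq:match}
\mu_x(T)\le\nu(T)+\gamma\qquad\text{for every initial segment $T$ of an order in }\cO(\nu).
\end{equation}
Then some $y\in L_{i(\nu)}$ has $d(x,y)\le\gamma n+5\sqrt{\kappa n}$.
\end{lemma}

\begin{proof}
Choose $i(\nu)$ so that $L=L_{i(\nu)}$ satisfies $\nu^n(L)\ge1/M$. For $u\in[U]^t$, let
\[
h(u)=\Pr_{v\sim\nu^{n-t}}[uv\in L].
\]
Then $h$ is at least $1/M$ on the empty prefix, it is the indicator of $L$ on $[U]^n$, and $h(u)=\E_{a\sim\nu}h(ua)$ when $t<n$.

\medskip\noindent\textbf{Step 1: The orders.} Put $\eta=1/(4nM)$ and $R=16n^3M^2U$. For each $0\le t<n$, draw $R$ test suffixes independently from $\nu^{n-t-1}$. For $u\in[U]^t$ and $a\in[U]$, let $F_u(a)$ be the fraction of these suffixes $v$ with $uav\in L$. We have $2U^ne^{-2R\eta^2}=2U^ne^{-2nU}<1$. So by Fact~\ref{fact:hoeffding}, for each $t$ we can fix the test suffixes so that
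\begin{equation}\label{eq:approx}
|F_u(a)-h(ua)|\le\eta\qquad\text{for all }u\in[U]^t,\ a\in[U].
\end{equation}
The function $F_u$ is determined by the trace of $u$ on the set of strings $av$, where $a\in[U]$ and $v$ is a test suffix. This set has size at most $UR\le(4nUM)^3$. Hence there are at most $W$ distinct functions $F_u$ for each $t$.

Let $\preceq_u$ sort $[U]$ by increasing $F_u$, with ties broken by the usual order. Let $\cO(\nu)$ be the list of these orders. It has at most $nW$ members, which have at most $nUW$ initial segments in total.

\medskip\noindent\textbf{Step 2: The edited stream.} We draw the $n$ items of $x$ in uniformly random order and build $y$ as we go. Suppose that $u=y_1\cdots y_t$ has been built. Let $r=n-t$, and let $\pi_t$ be the empirical distribution of the $r$ items that remain. Put
\[
j_t=\Bigl\lceil r\cdot\max_T\bigl(\pi_t(T)-\nu(T)\bigr)\Bigr\rceil,
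\]
where $T$ ranges over the initial segments of $\preceq_u$. One of these is $[U]$, so $0\le j_t\le r$. Mark the $j_t$ remaining items that are lowest in $\preceq_u$, breaking ties by position. Now draw the next item. If it is unmarked, it becomes $y_{t+1}$. If it is marked, we make an \emph{edit}, and $y_{t+1}$ is the largest element of $[U]$ under $\preceq_u$. At the end, $d(x,y)$ is at most the number of edits.

\medskip\noindent\textbf{Step 3: The stream often lands in $L$.} Condition on the first $t$ steps. For each initial segment $T\ne[U]$ of $\preceq_u$,
\[
\Pr[y_{t+1}\in T]=\max\{0,\ \pi_t(T)-j_t/r\}\le\nu(T).
\]
So $y_{t+1}$ stochastically dominates $\nu$ in the order $\preceq_u$. Since $F_u$ is nondecreasing in this order, $\E F_u(y_{t+1})\ge\nu(F_u)$. Applying \eqref{eq:approx} twice gives
\[
\E h(uy_{t+1})\ge\nu(F_u)-\eta\ge h(u)-2\eta.
\]
Summing over the $n$ steps, we obtain
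\begin{equation}\label{eq:land}
\Pr[y\in L]\ge\frac1M-2\eta n=\frac1{2M}.
\end{equation}

\medskip\noindent\textbf{Step 4: There are few edits.} The items that remain after $t$ steps form a uniformly random set of $r$ positions of $x$. For a fixed $T$, Fact~\ref{fact:hoeffding} shows that $\pi_t(T)\le\mu_x(T)+\sqrt{\kappa/r}$, except with probability $e^{-2\kappa}$. Suppose that this holds for every $t$ and every initial segment of an order in $\cO(\nu)$. By \eqref{eq:match} and $\kappa\ge1$,
\[
\sum_{t=0}^{n-1}\frac{j_t}{n-t}\le\sum_{r=1}^n\Bigl(\gamma+\sqrt{\frac\kappa r}+\frac1r\Bigr)\le\gamma n+4\sqrt{\kappa n}.
\]
The terms on the left are the conditional probabilities of an edit. By the martingale bound in Fact~\ref{fact:hoeffding}, the number of edits exceeds their sum by $\sqrt{\kappa n}$ with probability at most $e^{-2\kappa}$. Thus the probability of more than $\gamma n+5\sqrt{\kappa n}$ edits is at most
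\[
(n^2UW+1)\,e^{-2\kappa}=\frac{n^2UW+1}{(4nUMW)^2}<\frac1{2M}.
\]
By \eqref{eq:land}, some outcome has $y\in L$ and at most $\gamma n+5\sqrt{\kappa n}$ edits.
\end{proof}

\subsection{Finding a reference distribution}\label{sec:reference}

We now prove the first assertion of Theorem~\ref{thm:main}. Let $\gamma=\delta/4$, and assume for the moment that $n\ge25\kappa/\gamma^2$.

\paragraph{The list of orders.} For a distribution $\nu$ and a set $T$, let $\nu^T$ be obtained by multiplying the probabilities of the elements of $T$ by $e^{4\gamma}$ and renormalizing. We build a tree of distributions of depth $D=\lfloor\ln U/(2\gamma^2)\rfloor$. Its root is the uniform distribution. The children of $\nu$ are the distributions $\nu^T$, where $T$ is an initial segment of an order in $\cO(\nu)$.

Our list is the union of $\cO(\nu)$ over all nodes $\nu$. It does not depend on the stream. A node has at most $nUW\le e^\kappa$ children and at most $e^\kappa$ orders, so the list has length
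\[
m\le e^{\kappa(D+2)}=2^{O(\delta^{-2}K\log U)}.
\]

\paragraph{Decoding.} Let $\widetilde\mu(T)$ be the given estimates, so that $|\widetilde\mu(T)-\mu_x(T)|\le\gamma$ for every initial segment $T$ of an order in the list. Algorithm~\ref{alg:decode} uses them to walk down the tree.

\begin{algorithm}[h]
\caption{Recovering an answer from approximate ranks}\label{alg:decode}
\begin{algorithmic}[1]
\Procedure{Decode}{$\widetilde\mu$}
\State $\nu\gets$ the uniform distribution on $[U]$
\While{an initial segment $T$ of an order in $\cO(\nu)$ has $\widetilde\mu(T)>\nu(T)+2\gamma$}
\State $\nu\gets\nu^T$
\EndWhile
\State \Return $o_{i(\nu)}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:decode}
Algorithm~\ref{alg:decode} makes at most $D$ updates and returns a $\delta$-correct answer.
\end{lemma}

\begin{proof}
Consider $\KL(\mu_x\|\nu)=\sum_a\mu_x(a)\ln(\mu_x(a)/\nu(a))$. It is at most $\ln U$ at the root, and it is never negative. When we update with $T$, we have $\mu_x(T)>\nu(T)+\gamma$. By the last part of Fact~\ref{fact:hoeffding},
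\begin{align*}
\KL(\mu_x\|\nu^T)-\KL(\mu_x\|\nu)&=-4\gamma\mu_x(T)+\ln\E_{a\sim\nu}e^{4\gamma\mathbf 1_T(a)}\\
&\le-4\gamma\bigl(\mu_x(T)-\nu(T)\bigr)+2\gamma^2\le-2\gamma^2.
\end{align*}
So there are at most $D$ updates, and the walk stays inside the tree.

When the walk stops, \eqref{eq:match} holds with $3\gamma$ in place of $\gamma$. Lemma~\ref{lem:steer} gives $y\in L_{i(\nu)}$ with $d(x,y)\le3\gamma n+5\sqrt{\kappa n}\le\delta n$. The answer $o_{i(\nu)}$ is correct for $y$.
\end{proof}

\paragraph{Dealing with short streams.} Suppose instead that $n<25\kappa/\gamma^2$. For each nonempty set of at most $n$ elements, take an order that has this set as an initial segment. There are at most $(U+1)^n=2^{O(\delta^{-2}K\log U)}$ such orders. The decoder finds any stream $x'$ that is within $\gamma$ of all the estimates, and returns a correct answer for $x'$. The set $T=\{a:\mu_x(a)>\mu_{x'}(a)\}$ has at most $n$ elements, so $d(x,x')=n(\mu_x(T)-\mu_{x'}(T))\le2\gamma n$. The answer is therefore $\delta$-correct.

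\subsection{Space and sample complexity}\label{sec:space}

It remains to solve Problem~\ref{prob:multi}. We use merge-and-reduce~\cite{BCEG07,ACH13}. We include its analysis because Section~\ref{sec:converse} needs an error bound in terms of second moments.

\begin{lemma}\label{lem:merge}
Let $Q$ be a finite nonempty family of real functions on $[U]$. Let $k\ge1$ be an integer, $J=\lfloor\log n\rfloor$ and $\beta=\sqrt{2\ln(4|Q|)/k}$. There is a deterministic fully mergeable sketch of $O(k\log n)$ words whose final state describes a distribution $\widetilde\mu$ with the following property. There are distributions $\mu_x=\mu_0,\mu_1,\dots,\mu_J=\widetilde\mu$ such that
\begin{equation}\label{eq:merge}
|\mu_{\ell+1}(q)-\mu_\ell(q)|\le\beta\sqrt{\mu_\ell(q^2)}\qquad\text{for all }q\in Q,\ 0\le\ell<J.
\end{equation}
In particular, $|\widetilde\mu(T)-\mu_x(T)|\le\beta\log n$ whenever $\mathbf 1_T\in Q$.
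\end{lemma}

\begin{proof}
The sketch keeps fewer than $2k$ items at each level $\ell$, and each of them has weight $2^\ell$. A stream element starts at level $0$. To merge two sketches, we unite them level by level. While some level has $2k$ items $a_1,\dots,a_{2k}$, we \emph{compact} them: we pair them up, move one item of each pair to the next level, and discard the other. This preserves the total weight, so level $J$ is never compacted.

Suppose that we chose the item from each pair at random. The weighted sum of $q$ would change by $2^\ell\sum_{i\le k}\pm(q(a_{2i-1})-q(a_{2i}))$. By Fact~\ref{fact:hoeffding}, this exceeds
\[
2^{\ell+1}\Bigl(\ln(4|Q|)\sum_{i\le2k}q(a_i)^2\Bigr)^{1/2}
\]
in absolute value with probability at most $1/(2|Q|)$. So some choice obeys this bound for all $q\in Q$, and the sketch uses the first such choice.

Let $\mu_\ell$ be the weighted distribution of all items that ever enter level $\ell$, together with the items left below level $\ell$ at the end. Their total weight is $n$. The compactions at level $\ell$ turn $\mu_\ell$ into $\mu_{\ell+1}$, and there are at most $n/(2k2^\ell)$ of them. By Cauchy--Schwarz,
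\[
n\,|\mu_{\ell+1}(q)-\mu_\ell(q)|\le2^{\ell+1}\Bigl(\ln(4|Q|)\cdot\frac{n}{2k2^\ell}\cdot\frac{n\mu_\ell(q^2)}{2^\ell}\Bigr)^{1/2}=n\beta\sqrt{\mu_\ell(q^2)}.\qedhere
\]
\end{proof}

\paragraph{Putting everything together.} Let $Q$ consist of the indicators of the at most $mU$ initial segments. Then $\log|Q|=O(\delta^{-2}K\log U)$. Lemma~\ref{lem:merge} achieves error $\delta/4$ with $k=O(\delta^{-2}\log|Q|\log^2n)$, which proves part (a) of Theorem~\ref{thm:main}.

For part (b), draw $O(\delta^{-2}\log|Q|)$ samples. By Fact~\ref{fact:hoeffding}, with probability at least $9/10$ the sample frequency of every initial segment is within $\delta/8$ of its true value. Corruption moves each frequency by at most another $\delta/8$, so the decoder applies. This completes the proof of Theorem~\ref{thm:main}.

\section{From samplers back to sketches}\label{sec:converse}

In this section we prove Theorem~\ref{thm:converse} and Corollary~\ref{cor:equiv}. Fix a numerical problem and a $\rho$-robust sampler with $s$ samples, where $\rho=0$ in part (b). Let $I(x)$ be the interval of correct answers for $x$. We say that $x$ and $x'$ \emph{conflict} if $I(x)$ lies entirely to the left of $I(x')$.

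It suffices to construct a sketch in which conflicting streams never reach the same state. In that case, the intervals of the finitely many streams that can reach a given state intersect pairwise. They then have a common point, which the decoder returns.

For $z\in[U]^s$, let $A(z)$ be a median of the sampler's output on $z$. For each of the at most $U^s$ values $c$ of $A$, let $B_c=\{z:A(z)\le c\}$.

\begin{lemma}\label{lem:separate}
If $x$ and $x'$ conflict, then some value $c$ of $A$ satisfies
\[
\Pr_{z\sim\mu_x^s}[z\in B_c]\ge\frac45\qquad\text{and}\qquad\Pr_{z\sim\mu_{x'}^s}[\ham(z,B_c)>\rho s]\ge\frac45.
\]
\end{lemma}

\begin{proof}
Call $z$ \emph{safe} for a stream if $A(z')$ is correct for that stream whenever $\ham(z,z')\le\rho s$. If $A(z')$ lies outside the correct interval, then the sampler fails on $z'$ with probability at least $1/2$. The adversary can turn every unsafe sample into such a $z'$. Hence the sample is safe with probability at least $4/5$.

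Let $c$ be the largest value of $A$ in $I(x)$. A sample that is safe for $x$ lies in $B_c$. Every point of $I(x')$ exceeds $c$, so a sample that is safe for $x'$ is at distance more than $\rho s$ from $B_c$.
\end{proof}

\subsection{Robust samplers}

Let $r=\lfloor\rho s\rfloor+1$ and $\Delta_c(z)=\min\{r,\ham(z,B_c)\}$. If we fix all coordinates of $z$ but one, then $\Delta_c$ takes at most two values, which are consecutive integers. It is therefore a constant plus the indicator of a subset of $[U]$. Let $Q$ be the family of these indicators, over all choices of $c$, the free coordinate and the fixed values. Then $|Q|\le sU^{2s}$.

Apply Lemma~\ref{lem:merge} with $\beta\log n\le\rho/4$. The sketch uses $O(\rho^{-2}s\log U\log^3n)$ words. If $x$ and $x'$ reach the same state, then $|\mu_x(q)-\mu_{x'}(q)|\le\rho/2$ for all $q\in Q$. Changing the distribution of one coordinate at a time gives
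\[
\Bigl|\E_{z\sim\mu_x^s}\Delta_c(z)-\E_{z\sim\mu_{x'}^s}\Delta_c(z)\Bigr|\le\frac{\rho s}2\qquad\text{for every }c.
\]
If $x$ and $x'$ conflicted, then by Lemma~\ref{lem:separate} the first expectation would be at most $r/5$ and the second at least $4r/5$, for some $c$. This is impossible because $3r/5>\rho s/2$. This proves part (a).

\subsection{Arbitrary samplers}

\paragraph{Smoothing the sampler.} Let $\Lambda=C(s+\log n)$ for a large constant $C$. Given a finite multiset $Z$, keep each item independently with probability $1/2$. If at least $s$ items remain, draw a sequence of $s$ of them without replacement. Let $G_c(Z)$ be the probability that at least $s$ items remain and that this sequence lies in $B_c$.

For a distribution $\pi$, write $Z\sim\mathrm{Poi}(\Lambda\pi)$ if the multiplicities of the elements $a$ in $Z$ are independent Poisson variables with means $\Lambda\pi(a)$. Define
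\[
P_c(\pi)=\E_{Z\sim\mathrm{Poi}(\Lambda\pi)}G_c(Z)=\Pr[\mathrm{Poi}(\Lambda/2)\ge s]\cdot\pi^s(B_c).
\]
The first factor is at least $9/10$. By Lemma~\ref{lem:separate}, conflicting streams satisfy
\begin{equation}\label{eq:gap}
P_c(\mu_x)-P_c(\mu_{x'})>\frac12\qquad\text{for some }c.
\end{equation}

Let $q_{c,Z}(a)=G_c(Z+a)-G_c(Z)$, where $Z+a$ is $Z$ with one more copy of $a$. These functions take values in $[-1,1]$, and they are much smaller on average.

\begin{lemma}\label{lem:energy}
For every $\pi$ and $c$, we have $\E_{Z\sim\mathrm{Poi}(\Lambda\pi)}\pi(q_{c,Z}^2)\le1/\Lambda$.
\end{lemma}

\begin{proof}
A Poisson variable $N$ of mean $\lambda$ satisfies $\lambda\E f(N+1)=\E[Nf(N)]$. Applying this to each multiplicity gives
\[
\Lambda\E\pi(q_{c,Z}^2)=\E\sum_{a\in Z}\bigl(G_c(Z)-G_c(Z-a)\bigr)^2,
\]
where the sum is over the items of $Z$, counted with multiplicity. Fix $Z$, and let $\xi_a\in\{\pm1\}$ record whether the item $a$ is kept. Then $G_c(Z)=\E g(\xi)$ for a function $g$ with values in $[0,1]$, and $G_c(Z-a)=\E[g(\xi)\mid\xi_a=-1]$. The difference is $\E[g(\xi)\xi_a]$. The variables $\xi_a$ are orthonormal, so the squares of these differences sum to at most $\E g(\xi)^2\le1$.
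\end{proof}

\paragraph{The sketch.} Let $Q$ consist of all $q_{c,Z}$ with $|Z|\le2\Lambda$, so that $\log|Q|=O(\Lambda\log U)$. Apply Lemma~\ref{lem:merge} with $\beta\sqrt\Lambda\log n\le1/40$. The sketch uses $O(\Lambda^2\log U\log^3n)$ words.

Fix $c$ and a level $\ell$, and let $\pi_\theta=(1-\theta)\mu_\ell+\theta\mu_{\ell+1}$ for $0\le\theta\le1$. For a Poisson variable, $\frac{d}{d\lambda}\E f(N)=\E[f(N+1)-f(N)]$. Therefore
\[
\frac{d}{d\theta}P_c(\pi_\theta)=\Lambda\E_{Z\sim\mathrm{Poi}(\Lambda\pi_\theta)}\bigl[\mu_{\ell+1}(q_{c,Z})-\mu_\ell(q_{c,Z})\bigr].
\]
The event $|Z|>2\Lambda$ has probability at most $e^{-\Lambda/3}$, and the bracket is always at most $2$ in absolute value. When $|Z|\le2\Lambda$, we use \eqref{eq:merge} together with the pointwise bound $\mu_\ell\le\pi_\theta/(1-\theta)$. Jensen's inequality and Lemma~\ref{lem:energy} then give, for $0<\theta<1$,
\[
\Bigl|\frac{d}{d\theta}P_c(\pi_\theta)\Bigr|\le\beta\sqrt{\frac{\Lambda}{1-\theta}}+2\Lambda e^{-\Lambda/3}.
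\]
Integrating over $\theta$ and summing over the levels,
\[
|P_c(\widetilde\mu)-P_c(\mu_x)|\le\bigl(2\beta\sqrt\Lambda+2\Lambda e^{-\Lambda/3}\bigr)\log n\le\frac1{10}.
\]
By \eqref{eq:gap}, conflicting streams cannot reach the same state. This proves part (b), and with it Theorem~\ref{thm:converse}.

\subsection{Equivalence of the five models}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
A mergeable sketch gives a deterministic one-pass algorithm, which is a special case of both the multi-pass and the pseudo-deterministic models. Suppose that we have an algorithm in either of these last two models. Clip its answer to $[0,1]$ and round it to the nearest multiple of $\delta$. The error is now at most $\eps+\delta/2$, and the answer has $b=O(\log(2/\delta))$ bits. Apply Theorem~\ref{thm:main} with $\delta/2$ in place of $\delta$. Since the statistic is Lipschitz, we obtain a mergeable sketch and a $\delta/16$-robust sampler, each with error $\eps+\delta$. Finally, Theorem~\ref{thm:converse}(a) turns a $\delta/16$-robust sampler into a mergeable sketch with no loss in accuracy.
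\end{proof}

\section{Lower bounds}\label{sec:lb}

To prove a lower bound we may fix the stream in advance. We can then use its own empirical distribution as the reference, which saves the cost of the tree. Given $x$ and $s\le n$, draw $s$ independent elements from $\mu_x$, and let $\widehat x$ be the stream of length $n$ that repeats them cyclically.

\begin{thm}\label{thm:lb}
Suppose that a problem has a cover of cost $\kappa$, and let $\gamma>0$ and $\kappa/\gamma^2\le s\le n$. For every stream $x$, with probability at least $3/4$, some answer is $6\gamma$-correct for both $x$ and $\widehat x$.
\end{thm}

\begin{proof}
Take $\nu=\mu_x$ in Lemma~\ref{lem:steer}, so that $x$ satisfies \eqref{eq:match}. For a fixed $T$, the value $\mu_{\widehat x}(T)$ is a weighted average of $s$ independent indicators with mean $\nu(T)$. Each weight is at most $2/s$, so the squares of the weights sum to at most $2/s$. By Fact~\ref{fact:hoeffding}, $\widehat x$ violates \eqref{eq:match} with probability at most $nUWe^{-\gamma^2s}\le1/4$. Otherwise, both streams are within distance $\gamma n+5\sqrt{\kappa n}\le6\gamma n$ of $L_{i(\nu)}$.
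\end{proof}

We apply this to constraint satisfaction. Fix a finite family of satisfiable predicates over a finite alphabet. An instance on $N$ variables is a stream of constraints, possibly repeated, each of which applies a predicate to distinct variables. Its \emph{value} is the largest fraction of constraints that one assignment satisfies. Let $\tau$ be the infimum of the value over all instances, so that always answering $\tau$ is the trivial approximation.

\begin{cor}\label{cor:csp}
Fix $0<\eps<(1-\tau)/2$. Distinguishing instances of value at least $1-\eps$ from instances of value at most $\tau+\eps$ requires $\Omega(N/p)$ bits for deterministic $p$-pass algorithms. It requires $\Omega(N/\log N)$ bits or qubits for one-pass pseudo-deterministic algorithms.
\end{cor}

In contrast, a bounded-error algorithm approximates Max-DICUT within any ratio below $4/9$ in $O(\log N)$ space, although the trivial ratio is $1/4$~\cite{CGV20}.

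\begin{proof}
Fix an instance of constant size and value at most $\tau+\eps/2$. Let $x$ consist of $N'=\Theta(N)$ copies of it on disjoint variables. Then $n=\Theta(N)$ and $U=N^{O(1)}$. Take $s=\lfloor\eps N'/16\rfloor$ and $\gamma=\eps/12$.

Call a sampled constraint \emph{crowded} if another sampled constraint comes from the same copy. Each one is crowded with probability at most $\eps/16$. By Markov's inequality, with probability at least $7/8$ the crowded constraints make up at most an $\eps/2$ fraction of $\widehat x$. The others use disjoint variables and can all be satisfied. In this case $\widehat x$ has value at least $1-\eps/2$.

The value is a Lipschitz statistic and $6\gamma=\eps/2$, so no answer is $6\gamma$-correct for both $x$ and such an $\widehat x$. By Theorem~\ref{thm:lb}, every cover has cost $\kappa>\gamma^2s=\Omega(N)$. Lemma~\ref{lem:cover}, with $b=1$, gives both bounds.
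\end{proof}

Lastly, we show that the square in Theorem~\ref{thm:converse}(b) is needed. The proof is a standard fooling set argument, as in~\cite{AMS99}.

\begin{prop}\label{prop:square}
There is a numerical problem with $n=U$ that has a sampler with $O(\sqrt U)$ samples, but requires $\Omega(U)$ bits deterministically in one pass.
\end{prop}

\begin{proof}
Let $U$ be even. The problem is to distinguish streams with $\mu_x$ uniform from streams with $\mu_x$ at total variation distance at least $1/8$ from uniform. This takes $O(\sqrt U)$ samples~\cite{Pan08}.

By a greedy choice, there are $2^{\Omega(U)}$ subsets of $[U]$ of size $U/2$ such that $|X\setminus Y|\ge U/8$ for any two of them. The stream that lists $X$ and then its complement is uniform. The stream that lists $Y$ and then the complement of $X$ misses $X\setminus Y$, so it is $1/8$-far from uniform. Hence all of these sets must lead to different memory states.
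\end{proof}

\end{document}
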